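\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bO}{\mathbf O}
\newcommand{\bL}{\mathbf L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\GL}{\mathrm{GL}}
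\newcommand{\Mat}{\mathrm{M}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title{On the Galois image for mod $p$ completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a definite unitary group in $n$ variables which splits at the places above $p$. We prove that, on every irreducible component of the Hecke algebra of its mod $p$ completed cohomology, the associated Galois representation has Zariski dense image in $\GL_n$, already on an inertia group above $p$. There is no condition on $n$, on $p$, on the ramification of $p$, or on the residual representation, which may be trivial. We deduce that the Eisenstein quotient of completed homology has $\mu$-invariant zero, and that every mod $p$ eigensystem deforms in equal characteristic, with no new ramification, to a representation with Zariski dense image.
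\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. The Galois representation carried by a $p$-adic family of automorphic forms is expected to have large image, unless the whole family comes from a smaller group. Results of this kind go back to Mazur and Wiles \cite{MW}; see \cite{HT} for groups of higher rank. In characteristic zero the image can be tested at classical points. Modulo $p$ this is impossible, since all the classical points of a family have the same reduction, and a family with large image could \emph{a priori} be congruent to an Eisenstein one. For ordinary families of modular forms Hida \cite{Hi} proved, under mild hypotheses, that the image stays large modulo $p$. His proof rests on the vanishing of the $\mu$-invariants of the Kubota--Leopoldt and Katz $p$-adic $L$-functions. The image over the full mod $p$ Hecke algebra of modular forms is studied in \cite{Be}, see also \cite{CLM}. These results in characteristic $p$ are all two-dimensional.

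In this paper we settle the problem for the completed cohomology of definite unitary groups of any rank. We first describe the setting.

Let $F/F^+$ be a CM extension of a totally real field, unramified at the finite places and split at those above $p$. Let $G$ be a unitary group in $n$ variables for $F/F^+$, compact at infinity and quasi-split at the finite places. Choose a nonempty set $\Sigma$ of places of $F^+$ above $p$ and a compact open subgroup $U^\Sigma\subset G(\mathbb A_{F^+}^{\infty,\Sigma})$. Let $E/\Q_p$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. For an $\cO$-module $R$, let $S(R)$ be the space of locally constant functions
\[G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^\Sigma\longrightarrow R .\]
The completed homology $M$ is the Pontryagin dual of $S(E/\cO)$. It is finite free over $\cO[\![\cG]\!]$, where $\cG$ is a small principal congruence subgroup of $\prod_{v\in\Sigma}G(F_v^+)$. Let $\T$ be the completed unramified Hecke algebra, and $\overline\T$ its quotient acting faithfully on $S(\F)$. To each prime $\fp$ of $\T$, with residue field $k(\fp)$, is attached a semisimple representation
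\[\rho_\fp:G_F\longrightarrow\GL_n\big(\overline{k(\fp)}\big).\]
Let $K$ be the completion of $F$ at a place above $\Sigma$, and $I_K$ its inertia group.

\begin{theorem}[Theorem \ref{thm:global}]\label{thm:intro-main}
For every minimal prime $\fP$ of $\overline\T$, the group $\rho_\fP(I_K)$ is Zariski dense in $\GL_n$.
\end{theorem}

In particular no component of $\overline\T$ is Eisenstein, induced, essentially self-dual (if $n\geq3$), or even locally reducible. As far as we know, for $n\geq3$ already the irreducibility of the global representation $\rho_\fP$ was open at Eisenstein maximal ideals. The usual approach is to compare dimensions. In \cite{Th} and \cite{ANT}, the reducible locus is made small by a Steinberg condition at an auxiliary place and by hypotheses on $F$. We need neither of these, nor any bound on a Selmer group, nor patching.

The first consequence is a vanishing theorem for a noncommutative $\mu$-invariant. Put $d=\dim\cG$, so that $\dim_\F S(\F)^{\cG^{p^m}}$ is a constant multiple of $p^{md}$.

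\begin{theorem}[Corollary \ref{cor:mu}]
Let $J\subset\T$ be an ideal defining the locus where $\rho_\fp$, or only $\rho_\fp|_{I_K}$, is reducible. Then $M/(\varpi,J)M$ is a torsion $\F[\![\cG]\!]$-module, and
\[\dim_\F S(\F)^{\cG^{p^m}}[J]=O(p^{m(d-1)}).\]
\end{theorem}

The second one provides one-dimensional points of characteristic $p$ with large image. Such points are the starting point of the method of Skinner and Wiles \cite{SW}.

\begin{theorem}[Corollary \ref{cor:curve}]
Every maximal ideal of $\overline\T$ contains a prime $\fq$ of dimension one such that $\rho_\fq(I_K)$ is Zariski dense in $\GL_n$.
\end{theorem}

Theorem \ref{thm:intro-main} follows from a local statement, Theorem \ref{thm:local}. It only uses that $M$ is free, and that the centre of the enveloping algebra acts on it through the Sen polynomial. The latter property was discovered by Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS1}.

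Here is an outline of the proof. The Iwasawa algebra has a valuation $w_s$ for each small $s>0$, and these degenerate to characteristic $p$ as $s\to0$. Since $M$ is free, a spectral argument gives points $x_s$ of $\T$ in characteristic zero which tend to $\fP$, and at which the size of the Sen weights is dictated by $w_s$. They are of order $1/s$, and by varying the open subgroup we may prescribe their Newton polygon.

On the Galois side, we show that the leading order of the Sen weights depends only on the representation modulo a small power of $p$ (Proposition \ref{prop:lipschitz}). Now the inertia group has cohomological dimension one. If $\rho_\fP(I_K)$ were in a proper subgroup of $\GL_n$, we could therefore lift $\rho_\fP|_{I_K}$ to characteristic zero together with this structure, and the lift would have the prescribed Newton polygon. When $s$ is irrational, the value group of the field of definition of the lift can be determined exactly. Three choices of Newton polygon then exclude all proper subgroups.

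The idea of drawing mod $p$ information from an infinitesimal character by letting the radius tend to $1$ comes from \cite{AW}, \cite{DPS2} and \cite{So}, where it is used to bound Gelfand--Kirillov dimensions. The estimates of \S\ref{sec:sen} are obtained by the method of Tate and Sen, in the form given in \cite{BC}, with constants that tend to zero along the cyclotomic tower.

We also say what is not proved. The freeness of $M$ is essential, so we obtain nothing for ordinary families. We prove Zariski density, and not that the image contains a congruence subgroup. We show that the reducible locus has positive codimension in each component, but we do not compute this codimension.

\medskip

The paper is organized as follows. In \S\ref{sec:sen} we prove two estimates for the Sen operator. In \S\ref{sec:iwasawa} we construct the points $x_s$. The local theorem is proved in \S\ref{sec:image} and applied to unitary groups in \S\ref{sec:global}.

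\subsection{Notation}

We write $G_k$ for the absolute Galois group of a field $k$ and $\chi$ for the cyclotomic character. Valuations in characteristic zero are normalized by $\val(p)=1$, and $|x|=p^{-\val(x)}$. Banach algebras are unital, with a submultiplicative ultrametric norm, and matrices carry the maximum norm. For real $s>0$, the congruence $x\equiv y\pmod{p^s}$ means $\|x-y\|\leq p^{-s}$. We shall use the inequality
\begin{equation}\label{eq:log}
\sup_{l\geq1}\,l\,p^{-ls}\leq 1/s .
\end{equation}
For a matrix $Y$ of size $n$ we write $\det(X-Y)=\sum_jc_j(Y)X^{n-j}$.

Throughout, $K/\Q_p$ is a finite extension of ramification index $e$, and we fix an embedding $\sigma:K\to E$. Determinants are meant in the sense of \cite{Ch}.

\section{Sen theory}\label{sec:sen}

In this section $k$ is a finite extension of $\Q_p$ or of $\widehat{\Q_p^{\rm nr}}$, and $C$ is the completion of $\overline k$. If $B$ is a Banach $k$-algebra, we put $B_C=B\hot_kC$.

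\subsection{The Sen operator}

Let $\rho:G_k\to B^\times$ be a continuous homomorphism. By Sen's theory \cite{Sen}, there are $P\in B_C^\times$ and $\theta\in B\otimes_k\overline k$ such that
\begin{equation}\label{eq:sen}
P^{-1}\rho(g)\,g(P)=\exp(\log\chi(g)\,\theta)
\end{equation}
for all $g$ in an open subgroup, and $\Theta_\rho=P\theta P^{-1}$ depends only on $\rho$. It is functorial in $B$, compatible with tensor products, and unchanged by restriction to an open subgroup or to inertia. For all $g\in G_k$ it satisfies
\begin{equation}\label{eq:equivariant}
\rho(g)^{-1}\Theta_\rho\,\rho(g)=g(\Theta_\rho).
\end{equation}
Suppose that $B=\Mat_n(R)$ with $R$ commutative. Then the \emph{Sen polynomial} $\det(X-\Theta_\rho)$ and the power sums
\[\tau_j(\rho)=\tr(\Theta_\rho^j)\]
have coefficients in $R$. When $R=L$ is a complete valued field, the above properties have the following standard consequences.
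\begin{enumerate}
\item[(S1)] The $\tau_j$ are additive in short exact sequences.
\item[(S2)] Let $\cH$ be a split reductive group and $h:G_k\to\cH(L)$ a continuous homomorphism. There is an element $\theta$ of the Lie algebra of a split maximal torus, over an extension of $L$, such that for every representation $U$ of $\cH$ the Sen polynomial of $U\circ h$ has roots $d\nu(\theta)$, where $\nu$ runs over the weights of $U$.
\item[(S3)] Let $k'/k$ be finite and $\rho':G_{k'}\to\GL_m(L)$ continuous. The Sen polynomial of $\Ind_{G_{k'}}^{G_k}\rho'$ is the norm, from $L\otimes_kk'$ to $L$, of the Sen polynomial of $\rho'\otimes_kk'$.
\end{enumerate}

\subsection{The cyclotomic tower}

Replacing $k$ by a finite extension $k'$ and $B$ by $B\otimes_kk'$ changes neither $B_C$ nor $\Theta_\rho$. So for the estimates below we may replace $k$ by $k(\mu_{p^a})$ for a fixed large $a\geq2$. We put $k_m=k(\mu_{p^{a+m}})$. Then $k_\infty/k$ is totally ramified with group $1+p^a\Z_p$, and we fix a topological generator $\gamma$. Let $R_m:\widehat k_\infty\to k_m$ be the normalized trace.

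\begin{lemma}\label{lem:tower}
If $a$ is large enough, there is $c\geq1$ such that for all $m\geq0$:
\begin{enumerate}
\item[(i)] $R_m$ has norm at most $p^{c/p^m}$;
\item[(ii)] $\val((\gamma-1)x)>\val(x)+p^{-m}/(p-1)$ for $x\in k_m^\times$;
\item[(iii)] on $\ker R_m$, the map $\gamma-1$ has an inverse of norm at most $p^{c/p^m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[\S3.1]{Ta}, the different of $k_{m+1}/k_m$ has valuation $1+O(p^{-a-m})$. So the normalized trace from $k_{m+1}$ to $k_m$ lowers valuations by $O(p^{-m})$, and summing these losses gives (i).

Let $i$ be the ramification break of $k_1/k$, and $e_m$ the absolute ramification index of $k_m$. The different of $k_1/k$ has valuation $(p-1)(i+1)/e_1$. Hence $i/e_1$ tends to $1/(p-1)$ as $a$ grows, and we take $a$ so large that $i/e_1>1/(p(p-1))$. For $m\geq1$, $i$ is also the first break of the cyclic extension $k_m/k$. Therefore $\gamma-1$ raises valuations on $k_m$ by at least $i/e_m=p^{1-m}i/e_1$. This gives (ii).

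Let $\zeta_j$ be a primitive $p^{a+j+1}$-th root of unity, and $\eta=\gamma(\zeta_j)/\zeta_j$. Then $\eta\in k_j$ and $\val(\eta-1)=p^{-j}/(p-1)$. For $0<b<p$ and $x\in k_j$ we have
\[(\gamma-1)(\zeta_j^bx)=\zeta_j^b\big((\eta^b-1)\gamma(x)+(\gamma-1)x\big).\]
By (ii), $\gamma-1$ raises valuations on $\zeta_j^bk_j$ by exactly $p^{-j}/(p-1)$. It is thus bijective on this finite dimensional $k$-vector space. Any $x\in k_\infty\cap\ker R_m$ is the finite sum
\[x=\sum_{j\geq m}\sum_{0<b<p}\zeta_j^bR_j(\zeta_j^{-b}x),\]
so (iii) follows from (i), after increasing $c$.
\end{proof}

Let $H=G_{k_\infty}$. Every finite extension of $k_\infty$ has elements of trace $1$ with absolute value arbitrarily close to $1$ \cite[\S3.2]{Ta}. Averaging with such elements, as in \cite[\S3.2]{BC}, gives the following two facts.
\begin{enumerate}
\item[(T1)] A continuous cocycle $H\to B_C^\times$ which is $\equiv1\pmod{p^s}$ is trivialized by an element which is $\equiv1\pmod{p^{s/2}}$.
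\item[(T2)] For $y\in B_C$ there is $y'\in B_C^H=B\hot_k\widehat k_\infty$ such that $\|y-y'\|\leq p\sup_{h\in H}\|hy-y\|$.
\end{enumerate}

\subsection{The size of the Sen operator}

\begin{proposition}\label{prop:size}
There is a constant $C_0$, depending only on $k$, with the following property. If $0<s\leq1$ and $\rho:G_k\to B^\times$ is continuous and $\equiv1\pmod{p^s}$, then $\|\Theta_\rho\|\leq C_0/s$.
\end{proposition}

\begin{proof}
Write $\val=-\log_p\|\cdot\|$. By (T1), after a change of basis $\equiv1\pmod{p^{s/2}}$ the cocycle $\rho$ factors through $\Gal(k_\infty/k)$. Its value $U\in B\hot_k\widehat k_\infty$ at $\gamma$ is $\equiv1\pmod{p^{s/2}}$. Let $m$ be minimal with $c/p^m\leq s/16$, so that $p^{-m}>s/(16pc)$.

Write $U=1+U_1+U_2$ with $U_1\in B\otimes_kk_m$ and $R_m(U_2)=0$. Both $U_i$ have valuation at least $3s/8$. Put $Z=(1-\gamma)^{-1}U_2$, so that $\val Z\geq\val U_2-s/16\geq5s/16$. Then
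\[(1+Z)^{-1}\,U\,\gamma(1+Z)=1+U_1+U_3,\qquad \val U_3\geq\val U_2+s/4 .\]
Decompose $U_3$ by $R_m$. The new $U_1$ still has valuation at least $3s/8$, and the valuation of $U_2$ has increased by at least $s/8$. Iterating, we arrive at $U\in B\otimes_kk_m$ with $U\equiv1\pmod{p^{s/4}}$. The total change of basis $P$ satisfies $\|P^{\pm1}\|\leq1$.

Consider the operator $\delta(x)=U\gamma(x)$ on $B\otimes_kk_m$. By Lemma \ref{lem:tower}(ii),
\[\|\delta-1\|\leq p^{-s_1},\qquad s_1=\min\big(s/4,\ p^{-m}/(p-1)\big),\]
and $s_1/s$ is bounded below. By \eqref{eq:log}, $\|\log\delta\|\leq1/s_1$. The operator $\delta^{p^m}$ is left multiplication by the value of the cocycle at $\gamma^{p^m}$. Therefore \eqref{eq:sen} holds with $\theta=(\log\delta)(1)/\log\chi(\gamma)$, and the result follows.
\end{proof}

\subsection{Congruences}

\begin{lemma}\label{lem:tate}
Let $R$ be a commutative Banach $k$-algebra and $z:G_k\to R_C$ a continuous additive cocycle. Suppose that, on an open subgroup, $z$ is cohomologous to $b\log\chi$ with $b\in R$. Then $\|b\|\leq C_1\sup_g\|z_g\|$, where $C_1$ depends only on $k$.
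\end{lemma}

\begin{proof}
By corestriction, $z_g=b\log\chi(g)+(g-1)y$ on all of $G_k$, for some $y\in R_C$. With $y'$ as in (T2), the element $b\log\chi(\gamma)+(\gamma-1)y'$ has norm at most $p\sup_g\|z_g\|$. Now apply $R_0$, which kills $(\gamma-1)y'$.
\end{proof}

The next proposition is the main result of this section. Since $\tau_j$ is of order $s^{-j}$, it says that the relative error is of order $s/s'$.

\begin{proposition}\label{prop:lipschitz}
Assume that $k$ is finite over $\widehat{\Q_p^{\rm nr}}$. Let $L$ be a complete valued extension of $k$, and $\rho,\rho':G_k\to\GL_n(\cO_L)$ continuous representations. Suppose that $0<2s\leq s'\leq1$ and
\[\rho\equiv1\pmod{p^s},\qquad\rho'\equiv\rho\pmod{p^{s'}}.\]
Then $|\tau_j(\rho')-\tau_j(\rho)|\leq C_2\,s^{1-j}/s'$, where $C_2$ depends only on $k$ and $j$.
\end{proposition}

\begin{proof}
The group $G_k$ has cohomological dimension at most $1$, so its maximal pro-$p$ quotient is free on a set $(g_i)$ converging to $1$ \cite[II.2.1, II.3.3]{Se}. Both representations factor through this quotient. Let $R$ be the Banach algebra of power series over $L$ converging on the disc $|t|\leq p^{s'/2}$, and put
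\[\rho_t(g_i)=\rho(g_i)+t\big(\rho'(g_i)-\rho(g_i)\big)\in\GL_n(R).\]
These matrices tend to $1$ and are $\equiv1\pmod{p^s}$. Modulo any power of $p$ they generate a finitely generated nilpotent group of $p$-power exponent, that is, a finite $p$-group. So they define a continuous representation $\rho_t\equiv1\pmod{p^s}$, which specializes to $\rho$ and $\rho'$ at $t=0$ and $t=1$. Let $\Theta$ be its Sen operator and $f=\tau_j(\rho_t)\in R$.

The derivation $\partial=d/dt$ has norm at most $1$. Put
\[z_g=\tr\big(\Theta^{j-1}\,\partial\rho_t(g)\,\rho_t(g)^{-1}\big).\]
This is a cocycle by \eqref{eq:equivariant}, and $\|z_g\|\leq(C_0/s)^{j-1}$ by Proposition \ref{prop:size}. On an open subgroup we may substitute \eqref{eq:sen}. With $y=\tr(\Theta^{j-1}\,\partial P\,P^{-1})$, this gives
\[z_g=y-g(y)+\log\chi(g)\tr(\theta^{j-1}\partial\theta)=y-g(y)+\log\chi(g)\,\partial f/j .\]
By Lemma \ref{lem:tate}, $\|\partial f\|\leq C_1(C_0/s)^{j-1}$. If $\partial f=\sum_l b_lt^l$, then $|b_l|\leq\|\partial f\|\,p^{-ls'/2}$ and $f(1)-f(0)=\sum_lb_l/(l+1)$. We conclude by \eqref{eq:log}.
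\end{proof}

\section{Iwasawa modules with an infinitesimal character}\label{sec:iwasawa}

\subsection{The setting}\label{ss:setting}

Let $(A,\fm)$ be a complete noetherian local $\cO$-algebra with residue field $\F$, and $D$ a continuous $n$-dimensional determinant of $G_K$ over $A$. By \cite[Prop.~3.6]{WE}, the associated Cayley--Hamilton algebra $\cE$ is a finite $A$-module, and $G_K\to\cE^\times$ is $\fm$-adically continuous. If $x$ is a homomorphism from $A$ to an algebraically closed field, we denote by $\rho_x$ the semisimple representation with determinant $x\circ D$. It factors through $\cE$. In particular $\rho_\fp$ is defined for every prime $\fp$.

For each affinoid $\mathrm{Sp}\,R$ in $(\Spf A)^{\rm rig}$, take the Sen operator of $G_K\to(\cE\otimes_AR)^\times$, where $R$ is a $K$-algebra via $\sigma$. The traces of its powers lie in $R$. By Newton's identities we obtain analytic functions $a_1,\dots,a_n$ on $(\Spf A)^{\rm rig}$ with the following property. For every complete algebraically closed extension $L$ of $E$ and every continuous $\cO$-algebra map $x:A\to\cO_L$, the Sen polynomial of $\rho_x$ is
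\[X^n+a_1(x)X^{n-1}+\dots+a_n(x).\]
We write the $a_j$ as power series in generators of $\fm$, converging on the open unit polydisc.

Let $\cG$ be a uniform pro-$p$ group with Lie algebra $\fg$ and distribution algebra $\mathcal D(\cG,E)$. Let $M$ be a finite free $\cO[\![\cG]\!]$-module with a continuous action of $A$ commuting with $\cG$. Then the series $a_j$ converge to endomorphisms of $\mathcal D(\cG,E)\otimes_{\cO[\![\cG]\!]}M$.

\begin{definition}\label{def:infchar}
We say that $M$ \emph{has infinitesimal character $D$} if there are a surjective $\Q_p$-linear map $\beta:\fg^*\to\Mat_n(K)$ and elements $z_1,\dots,z_n\in U(\fg)\otimes_{\Q_p}E$ such that:
\begin{enumerate}
\item[(a)] $z_j$ has order $j$, and its symbol is the polynomial function $\sigma\circ c_j\circ\beta$ on $\fg^*$;
\item[(b)] $z_j$ and $a_j$ have the same action on $\mathcal D(\cG,E)\otimes_{\cO[\![\cG]\!]}M$.
\end{enumerate}
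\end{definition}

For the rest of this section we assume that $M$ has infinitesimal character $D$. We fix an associated prime $\fP$ of the $A$-module $M/\varpi M$, and a matrix $Y\in\GL_n(K)$, with eigenvalues $y_1,\dots,y_n$.

\subsection{Valuations on the Iwasawa algebra}

Fix $N_0>\max(0,\val\det Y)$. Choose a basis $\eta_1,\dots,\eta_d$ of $\fg^*$ with $\beta(\eta_1)=Y$, and let $\xi_1,\dots,\xi_d$ be the dual basis. After multiplying $\eta_2,\dots,\eta_d$ by a large power of $p$, we may assume that for all $j$
\begin{equation}\label{eq:symbol}
\sigma\circ c_j\circ\beta\ \in\ \sigma(c_j(Y))\,\xi_1^j+p^{N_0}\cO[\xi_1,\dots,\xi_d].
\end{equation}
For a large integer $a$, the elements $g_l=\exp(p^a\xi_l)$ form an ordered basis of a uniform open subgroup $G_0\subset\cG$ with $[G_0,G_0]\subset G_0^{p^2}$. Put $\Lambda=\cO[\![G_0]\!]$ and $b_l=g_l-1$. For $s\geq0$ define
\[w_s\Big(\sum_\alpha\lambda_\alpha b^\alpha\Big)=\min_\alpha\big(\val\lambda_\alpha+s|\alpha|\big).\]
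For small $s>0$ this is a valuation on $\Lambda$, whose graded ring is the commutative polynomial ring on the symbols of $\varpi$ and of the $b_l$. The algebra $\mathcal D(G_0,E)$ is the projective limit of the completions $\Lambda_s$ of $\Lambda[1/p]$. We refer to \cite[\S4]{ST}; the rationality of $s$ assumed there is irrelevant here, since $w_s$ is continuous in $s$ and $w_s(b_lb_{l'}-b_{l'}b_l)>2s$.

These valuations, and the $\varpi$-adic valuation $w_0$, extend to the skew field of fractions $Q$ of $\Lambda$. For each $q\in Q^\times$ there is an integer $\deg q$ such that
\begin{equation}\label{eq:deg}
w_s(q)=w_0(q)+s\deg q\qquad\text{for all small }s,
\end{equation}
and the symbol of $q$ does not depend on the small number $s$. Indeed, if $q\in\Lambda\smallsetminus\varpi\Lambda$, the symbol is the leading form of $q\bmod\varpi$. If $s$ is irrational, the residue field of $w_s$ is $\kappa_Q=\F(b_2/b_1,\dots,b_d/b_1)$.

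All the elements $\xi_l=p^{-a}\log(1+b_l)$ have the same valuation
\[\lambda_s=\min_{m\geq0}(p^ms-m)-a\ \in\ \Z+\Z s,\]
and $s\,p^{-\lambda_s}$ stays between two positive constants as $s\to0$.

\begin{definition}
Given $s$, a monic polynomial of degree $n$ over a valued field has \emph{type $Y$} if its roots have valuations $\lambda_s+\val(y_1),\dots,\lambda_s+\val(y_n)$.
\end{definition}

\begin{lemma}\label{lem:type}
For small $s$, a polynomial $X^n+\alpha_1X^{n-1}+\dots+\alpha_n$ with $\val\alpha_j=w_s(z_j)$ for all $j$ has type $Y$.
\end{lemma}

\begin{proof}
The terms of lower order in $z_j$ have valuation at least $(j-1)\lambda_s-O(1)$, and $\lambda_s\to-\infty$. So \eqref{eq:symbol} gives, for small $s$,
\[\min\big(w_s(z_j)-j\lambda_s,\ N_0\big)=\min\big(\val c_j(Y),\ N_0\big).\]
The Newton polygon of $\det(X-Y)$ lies strictly below $N_0$, and the lemma follows.
\end{proof}

\subsection{Simultaneous eigen-seminorms}

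The following lemma, of Perron--Frobenius type, replaces the existence of common eigenvectors. Let $Q$ be any skew field with an ultrametric absolute value, and $V$ a left $Q$-vector space with basis $e_1,\dots,e_r$ and maximum norm $\|\cdot\|$. By a seminorm on $V$ we mean an ultrametric one with $\nu(qx)=|q|\nu(x)$. We put $[\nu]=\max_i\nu(e_i)$.

\begin{lemma}\label{lem:seminorm}
Let $\cT$ be a commutative ring of endomorphisms of $V$, and $u\in\cT$. There are a seminorm $\nu$ on $V$ with $[\nu]=1$ and a multiplicative seminorm $|\cdot|$ on $\cT$ such that
\[\nu(tx)=|t|\,\nu(x)\quad(t\in\cT,\ x\in V),\qquad |u|=\lim_N\|u^N\|^{1/N}.\]
\end{lemma}

\begin{proof}
Since $\nu\leq[\nu]\,\|\cdot\|$, the seminorms with $[\nu]=1$ form a compact set for pointwise convergence. Let $\nu$ be one of them and $t\in\cT$, and put $\varrho=\limsup_N[\nu\circ t^N]^{1/N}$. We construct $\nu'$ with $[\nu']=1$ and $\nu'\circ t=\varrho\nu'$.

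Let $\epsilon>0$. If $\varrho=0$, put $\nu_\epsilon=\sup_{N\geq0}\epsilon^{-N}\nu\circ t^N$, so that $\nu_\epsilon\circ t\leq\epsilon\nu_\epsilon$. If $\varrho>0$, choose $N_1$ with $\varrho^{-N_1}[\nu\circ t^{N_1}]\geq\epsilon^{-1}p^{-\epsilon N_1}$ and put
\[\nu_\epsilon=\sup_{N\geq0}\ p^{-\epsilon|N-N_1|}\varrho^{-N}\,\nu\circ t^N .\]
In this case
\[\nu_\epsilon\circ t\leq p^\epsilon\varrho\,\nu_\epsilon,\qquad\nu_\epsilon\leq\max\big(p^\epsilon\varrho^{-1}\nu_\epsilon\circ t,\ \epsilon[\nu_\epsilon]\,\nu\big).\]
In both cases we may take for $\nu'$ a limit point of $\nu_\epsilon/[\nu_\epsilon]$ as $\epsilon\to0$.

Any relation $\nu\circ t'=\varrho'\nu$ with $t'\in\cT$ is inherited by $\nu'$. Starting from $\|\cdot\|$ and $t=u$, we can thus treat any finite subset of $\cT$, and then all of $\cT$ by compactness. The function $|t|=[\nu\circ t]$ is multiplicative and ultrametric.
\end{proof}

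\subsection{Points near the boundary}

We fix a sequence of small irrational numbers $s>0$ tending to $0$, and a nonprincipal ultrafilter on it. The words ``for almost all $s$'' refer to this ultrafilter. Let $r$ be the rank of $M$ over $\Lambda$.

\begin{proposition}\label{prop:points}
For almost all $s$ there are a complete algebraically closed extension $L_s$ of $E$ and a continuous $\cO$-algebra map $x_s:A\to\cO_{L_s}$, with the following properties.
\begin{enumerate}
\item[(i)] There is $c>0$, independent of $s$, with $\val x_s(t)\geq cs$ for all $t\in\fm$.
\item[(ii)] The Sen polynomial of $\rho_s:=\rho_{x_s}$ has type $Y$.
\item[(iii)] If $t\in\fP$, then $\val x_s(t)/s\to\infty$.
\item[(iv)] If $t\notin\fP$, there is $v_0(t)\in\frac1{r!}\Z$ such that $\val x_s(t)=s\,v_0(t)$ for almost all $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cO_Q$ be the valuation ring of $w_0$. Put $\cL=\cO_Q\otimes_\Lambda M$ and $V=Q\otimes_\Lambda M$.

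\textbf{Step 1.} We isolate $\fP$. Each $\cL/\varpi^N\cL$ has finite length over $\cO_Q$. By Fitting's lemma, the $\varpi$-adic completion of $\cL$ is a finite direct sum of nonzero $A$-stable free modules $\cL_i$, indexed by distinct primes $\fP_i$. The elements of $\fP_i$ are topologically nilpotent on $\cL_i$, and the other elements of $A$ are bijective on it. The $\fP_i$ are the associated primes of $\cL/\varpi\cL$, hence of $M/\varpi M$. Say $\fP=\fP_1$.

Choose $t'\in\fP$ outside every $\fP_i$ which does not contain $\fP$. After adding a power of $\varpi$, we may assume that $t'$ is invertible on $V$. Choose $t''\notin\fP$ lying in every $\fP_i$ which strictly contains $\fP$. For large $N$, the endomorphism $u=(t'')^N(t')^{-r}$ preserves $\cL_i$ for $i\neq1$. On $\cL_1[1/p]$ it is invertible, and $u^{-1}\cL_1\subset\varpi\cL_1$.

Let $e_1,\dots,e_r$ be a basis of $\cL$ which is $\varpi$-adically close to a basis adapted to $\cL_1\oplus\bigoplus_{i\neq1}\cL_i$, the first $r_1$ vectors corresponding to $\cL_1$. In the resulting block decomposition of $u$, the block $u_{11}$ is invertible with $u_{11}^{-1}\equiv0\pmod\varpi$, and the other three blocks are integral.

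\textbf{Step 2.} We construct $x_s$. Give $Q$ the absolute value $p^{-w_s}$. By \eqref{eq:deg}, for small $s$ we have $\|u_{11}^{-1}\|\leq|\varpi|^{1/2}$, and the other blocks have norm at most $|\varpi|^{-1/4}$. So $u$ preserves the set of vectors whose norm is attained on the first block, and multiplies their norms by at least $|\varpi|^{-1/2}$. Let $\cT$ be the ring of endomorphisms of $V$ generated by $A$ and the inverses of those elements of $A$ which are invertible on $V$. Lemma \ref{lem:seminorm} gives $\nu$ and $|\cdot|$ with $|u|\geq|\varpi|^{-1/2}$. The multiplicative seminorm $|\cdot|$ is induced by a homomorphism $x_s:\cT\to L_s$, with $L_s$ complete and algebraically closed.

The seminorm $\nu$ attains its supremum over $M$ on a $\Lambda$-basis. Hence $x_s(A)\subset\cO_{L_s}$. A fixed power of $\fm$ maps $M$ into $(\varpi,b_1,\dots,b_d)M$, which gives (i) and the continuity of $x_s$. Next, $\nu$ extends continuously to $\Lambda_s\otimes_\Lambda M$. On this module $z_j$ multiplies $\nu$ by $p^{-w_s(z_j)}$, and $a_j$ multiplies it by $|a_j(x_s)|$. So $\val a_j(x_s)=w_s(z_j)$ by Definition \ref{def:infchar}(b), and (ii) follows from Lemma \ref{lem:type}.

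\textbf{Step 3.} We prove (iii) and (iv). By \eqref{eq:deg}, a fixed vector $x\in\varpi^l\cL$ satisfies $\nu(x)\leq|\varpi|^lp^{O(s)}$. For $i>r_1$ we have $ue_i\in\cL$, so $\nu(e_i)<1$ for small $s$. After renumbering, we may thus assume that $\nu(e_1)=1$ for almost all $s$.

If $t\in\fP$, then $t^re_1\in\varpi\cL$, which gives (iii). If $t\notin\fP$, then $e_1\in t\cL+\varpi\cL$, which gives $\val x_s(t)=O(s)$. For any $t\in\cT$ there is a nontrivial relation
\begin{equation}\label{eq:relation}
\sum_{l=0}^rq_l\,t^le_1=0\qquad(q_l\in Q),
\end{equation}
independent of $s$. We normalize it so that a coefficient for which $(w_0(q_l),\deg q_l)$ is lexicographically minimal equals $1$. The minimum of $w_s(q_l)+l\val x_s(t)$ must be attained at least twice. For $t\in A\smallsetminus\fP$ and small $s$, it is attained only at indices with $w_0(q_l)=0$. So $\val x_s(t)/s\in\frac1{r!}\Z$. Being bounded, this quantity is constant for almost all $s$.
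\end{proof}

Note that $\fP\neq\fm$. Otherwise Step 3 would show that the $x_s$ stay in one affinoid, on which $a_n$ is bounded, contrary to (ii). Hence $v_0$ extends to a nontrivial discrete valuation on $k(\fP)$, positive on $\fm$.

Let $\bO$ be the quotient of the ultraproduct of the rings $\cO_{L_s}$ by the prime ideal of those $(y_s)$ with $\val(y_s)/s\to\infty$ along the ultrafilter. It is a valuation ring of characteristic $p$, and its fraction field $\bL$ is algebraically closed. By Proposition \ref{prop:points}, the $x_s$ embed $k(\fP)$ in $\bL$, and $k(\fP)\cap\bO$ is the valuation ring of $v_0$.

\begin{proposition}\label{prop:residue}
Let $f_1,\dots,f_h\in k(\fP)$ be units for $v_0$ whose residues are algebraically independent over $\F_p$, and let $(f_{l,s})_s$ represent $f_l$ in $\bO$. Then for almost all $s$ the residues of $f_{1,s},\dots,f_{h,s}$ are algebraically independent over $\F_p$.
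\end{proposition}

\begin{proof}
Write $f_l$ as a quotient of two elements of $A\smallsetminus\fP$. After adding a power of $\varpi$ to the denominator, this quotient is an element of $\cT$, still denoted $f_l$, and we may take $f_{l,s}=x_s(f_l)$. Let $\mathfrak r_s\subset\F_p[X_1,\dots,X_h]$ be the prime ideal of relations among the residues.

The quotient $\{\nu\leq1\}/\{\nu<1\}$ is a module over $\kappa_Q[X_1,\dots,X_h]$, with $X_l$ acting by $f_l$. The annihilator $\mathfrak a_s$ of the class of $e_1$ satisfies $\mathfrak a_s\cap\F_p[X_1,\dots,X_h]=\mathfrak r_s$. Reducing \eqref{eq:relation} for $t=f_l$, we see that $\mathfrak a_s$ contains a nonzero polynomial in $\kappa_Q[X_l]$ which does not depend on $s$. So the primes containing $\mathfrak a_s$ belong to a fixed finite set, and $\mathfrak r_s$ is the contraction of one of them. Therefore $\mathfrak r_s$ is equal to a fixed ideal $\mathfrak r$ for almost all $s$.

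If $\phi$ is a nonzero polynomial over $\F_p$, then $\phi(f_1,\dots,f_h)$ is a unit of $\bO$. So $\phi\notin\mathfrak r_s$ for almost all $s$, and $\mathfrak r=0$.
\end{proof}

\section{The image of inertia}\label{sec:image}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:local}
Let $A$, $D$ and $M$ be as in \S\ref{ss:setting}, and assume that $M$ has infinitesimal character $D$. For every associated prime $\fP$ of $M/\varpi M$, the group $\rho_\fP(I_K)$ is Zariski dense in $\GL_n$.
\end{theorem}

We put $k=\widehat{K^{\rm nr}}$ and $I=I_K=G_k$.

\subsection{Lifts to characteristic zero}\label{ss:lifts}

Fix $\fP$ and $Y$, and keep the notation of \S\ref{sec:iwasawa}. We embed $\overline{k(\fP)}$ in $\bL$, and we extend $\sigma$ to an embedding $C\to L_s$.

Let $\rho_0:G_K\to\GL_n(\Omega)$ be a realization of $\rho_\fP$ over a finite extension $\Omega$ of $k(\fP)$. The ring $\cV=\Omega\cap\bO$ is a discrete valuation ring, and we still write $v_0$ for its valuation. As $\rho_0$ factors through $\cE$, it is continuous for $v_0$. Let $\pi$ be a uniformizer and $\kappa$ the residue field. After choosing a coefficient field, we have $\cV/\pi^N=\kappa[\pi]/\pi^N$. Let $I'\subset I$ be an open subgroup with $\rho_0(I')\subset\GL_n(\cV)$.

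For a smooth $\F_p$-algebra $R$, let $\widetilde R$ be a $p$-adically complete smooth lift to $\Z_p$. Put $\cS=\widetilde R[\![\pi]\!]$, with the $(p,\pi)$-adic topology, so that $\cS/(p,\pi^N)=R[\pi]/\pi^N$.

\begin{proposition}\label{prop:approx}
Let $N\geq2$. There is a smooth $\F_p$-subalgebra $R\subset\kappa$ such that $\rho_0(I')\bmod\pi^N$ has entries in $R[\pi]/\pi^N$, and for almost all $s$ there are a continuous homomorphism $\iota_s:\cS\to\cO_{L_s}$ and a basis for $\rho_s$, with the following properties.
\begin{enumerate}
\item[(i)] $\pi_s=\iota_s(\pi)$ has valuation $s\,v_0(\pi)\in\Q s$.
\item[(ii)] The closed subfield $L_s'\subset L_s$ generated by $k$ and $\iota_s(\cS)$ has value group $\frac1e\Z+\Z\val(\pi_s)$.
\item[(iii)] On $I'$, the representation $\rho_s$ is integral and congruent to $\iota_s(\rho_0\bmod\pi^N)$ modulo $\pi_s^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
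Let $(\pi_s)$ represent $\pi$. A power of $\pi$ is the product of an element of $k(\fP)$ and a unit of $\bO$, so (i) follows from Proposition \ref{prop:points}(iv).

The group $\rho_0(I')\bmod\pi^N$ is finite, so its entries are defined over a finitely generated subalgebra $R\subset\kappa$. We enlarge $R$ so that it is smooth, and algebraic over a polynomial ring generated by residues of elements of $k(\fP)$. The ring $\bO/\pi^N$ is the ultraproduct of the rings $\cO_{L_s}/\pi_s^N$, and $R$ is finitely presented. So the map $R\to\bO/\pi^N$ comes from maps $R\to\cO_{L_s}/\pi_s^N$. By smoothness these lift to $\widetilde R\to\cO_{L_s}$, and we define $\iota_s$ by sending $\pi$ to $\pi_s$.

By Proposition \ref{prop:residue}, $R$ embeds in the residue field of $L_s$ for almost all $s$. So the nonzero elements of $\iota_s(\widetilde R)$ have integer valuation. As $\val(\pi_s)$ is irrational, the closed subfield generated by $\iota_s(\cS)$ has value group $\Z+\Z\val(\pi_s)$. Adjoining $\Q_p^{\rm nr}$ does not change this group. Adjoining $k$ then gives an extension of degree at most $e$ containing an element of valuation $1/e$. This proves (ii).

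Choose integral models for the $\rho_s$. They define an $A$-algebra map $\rho_\infty:\cE\to\Mat_n(\bL)$, whose semisimplification is $\rho_0$ by the Brauer--Nesbitt theorem. Put $\rho_\infty$ in block triangular form and contract the off-diagonal blocks. In this way we find a conjugate of $\rho_\infty$ such that $\rho_\infty-\rho_0$ has entries in $\pi^N\bO$ on a finite set of generators of $\cE$, hence on all of $\cE$. We conjugate the $\rho_s$ accordingly. Then the entries of $\rho_s(\cE)$ have valuation at least $-O(s)$. By Proposition \ref{prop:points}(i), there is $N'$, independent of $s$, such that the maps $\rho_s\bmod\pi_s^N$ and $\rho_0\bmod\pi^N$ factor through the finite set $\cE/\fm^{N'}\cE$. Thus (iii) amounts to finitely many congruences, each of which holds for almost all $s$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\cH$ be a smooth affine group scheme over $\Z$. Every homomorphism $I'\to\cH(R[\pi]/\pi^N)$ with open kernel lifts to a continuous homomorphism $I'\to\cH(\cS)$.
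\end{lemma}

\begin{proof}
Lift successively modulo the ideals $(p,\pi^N)(p,\pi)^i$. At each step the obstruction lies in $H^2(I',W)$ for a discrete $\F_p[I']$-module $W$. This group vanishes, as $I'$ has cohomological dimension at most $1$.
\end{proof}

In what follows $Y$, $\rho_0$ and $I'$ are fixed, then $N$ is chosen, and then $s$. We write $\alpha\approx_j\alpha'$ if $|\alpha-\alpha'|\leq C/(Ns^j)$ for almost all $s$, with $C$ independent of $N$ and $s$.

\begin{lemma}\label{lem:stable}
Assume that $N$ is large enough.
\begin{enumerate}
\item[(i)] Consider monic polynomials of degree $n$ over the fields $L_s$, such that the sum of the $j$-th powers of the roots is $\approx_j\tau_j(\rho_s)$ for $1\leq j\leq n$. They have type $Y$ for almost all $s$.
\item[(ii)] If $\widetilde\rho:I'\to\GL_n(\cS)$ is a continuous lift of $\rho_0\bmod\pi^N$, the Sen polynomial of $\iota_s\widetilde\rho$ has type $Y$ for almost all $s$.
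\end{enumerate}
\end{lemma}

\begin{proof}
(i) Divide all roots by an element of valuation $\lambda_s$, whose absolute value is of order $1/s$. The roots attached to $\rho_s$ then have the fixed valuations $\val(y_i)$. By Newton's identities, the coefficients of the two rescaled polynomials differ by $O(1/N)$. So they have the same Newton polygon if $N$ is large.

(ii) Let $I''\subset I'$ be the kernel of $\rho_0\bmod\pi$. It does not depend on $N$. Apply Proposition \ref{prop:lipschitz} to $I''$, with $\val(\pi_s)$ and $N\val(\pi_s)$ in place of $s$ and $s'$. We get $\tau_j(\iota_s\widetilde\rho)\approx_j\tau_j(\rho_s)$, and (i) applies.
\end{proof}

\subsection{End of the proof}

We use the following fact, valid in any characteristic: a connected subgroup of $\GL_n$ which acts irreducibly and has rank $n$ is equal to $\GL_n$. Indeed, it is reductive and contains a maximal torus of $\GL_n$, and its roots form a subsystem of $A_{n-1}$ whose Weyl group is transitive on the $n$ weights.

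\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $H$ be the Zariski closure of $\rho_\fP(I)$. Since $I$ is normal in $G_K$, the representation $\rho_\fP|_I$ is semisimple. Hence $H^\circ$ is reductive and acts semisimply. In each of the three steps below we choose a new matrix $Y$, and apply the constructions of \S\ref{sec:iwasawa} and \S\ref{ss:lifts} to it. By continuity, the inverse image of $H^\circ$ is open in $I$.

\textbf{Step 1.} \emph{The representation $\rho_\fP|_I$ is irreducible.} Let $Y$ be the companion matrix of $X^n-\varpi_K$, where $\varpi_K$ is a uniformizer of $K$. Suppose that $\rho_\fP|_I$ is a direct sum of representations of dimensions $n_1$ and $n-n_1$, with $0<n_1<n$. Choose $\rho_0$ so that $\rho_0|_I$ is integral and block diagonal, and take $I'=I$. Lemma \ref{lem:lift} gives a block diagonal lift $\widetilde\rho$. The Sen polynomial of $\iota_s\widetilde\rho$ then has a monic factor of degree $n_1$ over $L_s'$. By Lemma \ref{lem:stable}(ii), the constant term of this factor has valuation
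\[n_1\lambda_s+\frac{n_1}{ne}.\]
By Proposition \ref{prop:approx}(ii) this number lies in $\frac1e\Z+\Q s$. Since $\lambda_s\in\Z+\Z s$ and $s$ is irrational, $n$ divides $n_1$, a contradiction.

\textbf{Step 2.} \emph{The representation $\rho_\fP|_I$ is not induced from a proper open subgroup.} Let $Y=\mathrm{diag}(1,p,\dots,p^{n-1})$. Suppose that it is induced from $G_{k'}$, with $m=[k':k]>1$. Choose $\rho_0$ so that $\rho_0|_I$ is induced from an integral representation. Lift the latter by Lemma \ref{lem:lift}, and let $\widetilde\rho$ be the induction of this lift. A uniformizer of $k'$ has valuation $1/(em)$, which has order $m$ modulo the value group of $L_s'$. So $L_s'\otimes_kk'$ is a field. By (S3), the Sen polynomial of $\iota_s\widetilde\rho$ is a product of $m$ polynomials which are conjugate over the complete field $L_s'$, and which therefore have the same Newton polygon. But by Lemma \ref{lem:stable}(ii) its roots have pairwise distinct valuations, a contradiction.

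\textbf{Step 3.} \emph{The group $H^\circ$ has rank $n$.} Let $\nu_1,\dots,\nu_n$ be the weights of a maximal torus in the given representation. If the rank is less than $n$, there is a nontrivial relation $\sum_im_i\nu_i=0$ with $m_i\in\Z$. Choose a diagonal matrix $Y$ such that any two of the $\val(y_i)$ differ by more than $\max_{m_i\neq0}\val(m_i)$.

The group $H^\circ$ comes from a split reductive group $\cH$ over $\Z$. Its simple modules are defined over $\F_p$, so the given representation comes from a faithful representation $U_0$ of $\cH_{\F_p}$. We may thus choose $\rho_0$ and $I'$ so that $\rho_0|_{I'}=U_0\circ h$, where $h:I'\to\cH(\cV)$ is continuous and trivial modulo $\pi$. By Lemma \ref{lem:lift}, $h\bmod\pi^N$ lifts to $\widetilde h:I'\to\cH(\cS)$. Let $\theta$ be the element attached to $\iota_s\widetilde h$ by (S2).

For a representation $U$ of $\cH_{\F_p}$, choose a continuous lift to $\cO_{L_s}$ of $\iota_s(U\circ h\bmod\pi^N)$, and let $\tau_j(U)$ be its $j$-th power sum. Lifts exist by Lemma \ref{lem:lift}, and $\tau_j(U)$ is well defined up to $\approx_j$ by Proposition \ref{prop:lipschitz}. We make three observations.
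\begin{enumerate}
\item[$\bullet$] We have $\tau_j(U_0)\approx_j\tau_j(\rho_s)$, by Proposition \ref{prop:approx}(iii).
\item[$\bullet$] Up to $\approx_j$, $\tau_j(U)$ is additive in short exact sequences. This follows from (S1), as we may choose a block triangular lift.
\item[$\bullet$] If $U$ is the reduction of a representation of $\cH$ over $\Z$, then $\tau_j(U)\approx_j\sum_\nu d\nu(\theta)^j$, where $\nu$ runs over the weights of $U$. Here we use the lift given by $\widetilde h$.
\end{enumerate}
In the Grothendieck group, $U_0$ is a fixed integral combination of Weyl modules. It follows that
\[\tau_j(\rho_s)\approx_j\sum_{i=1}^nd\nu_i(\theta)^j\qquad(1\leq j\leq n).\]
By Lemma \ref{lem:stable}(i), the $d\nu_i(\theta)$ have valuations $\lambda_s+\val(y_i)$, in some order. By the choice of $Y$, the nonzero terms of $\sum_im_i\,d\nu_i(\theta)$ have pairwise distinct valuations. So this sum is not zero, a contradiction.

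By Step 3, the given representation of $H^\circ$ is multiplicity free. By Steps 1 and 2 and Clifford theory, it is irreducible. Hence $H^\circ=\GL_n$.
\end{proof}

\section{Global applications}\label{sec:global}

We return to the setting of the introduction.

\subsection{Completed homology}

Let $\mathcal X=G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^\Sigma$. We identify $\prod_{v\in\Sigma}G(F_v^+)$ with a product of general linear groups, one of which is $\GL_n(K)$. We take for $\cG$ a uniform principal congruence subgroup. It acts freely on $\mathcal X$ with finitely many orbits, so $M$ is finite free over $\cO[\![\cG]\!]$.

Fix a finite set of places of $F^+$, containing those above $p$ and those where $U^\Sigma$ is not hyperspecial. The algebra $\T$ is the closed subalgebra of $\mathrm{End}_{\cO[\![\cG]\!]}(M)$ generated by the Hecke operators at the split places outside this set. By \cite[Thm.~2.3]{Gu}, every automorphic representation of $G$ has a semisimple Galois representation, whose Frobenius polynomials at these places are the Hecke polynomials. It is de Rham above $p$. If the algebraic weight is $\lambda$, its $\sigma$-Hodge--Tate weights are the integers $\lambda_{\sigma,i}+n-i$, up to a sign and a shift which depend only on conventions. By interpolation \cite{Ch}, $\T$ carries a continuous $n$-dimensional determinant $D$ of $G_F$. It is a finite product of quotients of pseudodeformation rings, hence of complete noetherian local rings $\T_\fm$. As $E$ is large, their residue fields are $\F$.

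The following is a case of the principle of \cite{DPS1}. We repeat their density argument, since we allow Eisenstein ideals.

\begin{proposition}\label{prop:DPS}
For every maximal ideal $\fm$ of $\T$, the $\T_\fm$-module $M_\fm$ has infinitesimal character $D|_{G_K}$.
\end{proposition}

\begin{proof}
The dual of $\mathcal D(\cG,E)\otimes_{\cO[\![\cG]\!]}M$ is the space $C^{\rm la}(\mathcal X,E)$ of locally analytic functions. Let $W$ be an irreducible algebraic representation of $\cG$. Then $\Hom_\cG(W,C^{\rm la}(\mathcal X,E))$ is a space of classical automorphic forms, on which $\T$ acts semisimply. For each eigensystem $x$ occurring in it, $a_j(x)$ is a symmetric polynomial in the Hodge--Tate weights recalled above.

Consider the factor $\mathfrak{gl}_n(E)$ of $\fg\otimes_{\Q_p}E$ indexed by $K$ and $\sigma$. By the Harish-Chandra isomorphism, there is a central element of order $j$ in its enveloping algebra which acts on every $W$ by this scalar. Let $z_j$ be its image under the antipode. Then Definition \ref{def:infchar}(a) holds, where $\beta$ is given, up to sign, by the trace pairing on the factor $\Mat_n(K)$ of $\fg$.

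The transpose of $z_j-a_j$ is continuous and kills all algebraic vectors. These include the functions on $\mathcal X\cong\coprod\cG$ which are polynomial in the $\Q_p$-coordinates of the matrix entries. Such functions are dense in $C^{\rm la}(\mathcal X,E)$, by Amice's theorem on Mahler expansions. This proves (b).
\end{proof}

\subsection{Main results}

We need to follow Zariski density under specialization. For $0\neq m\in\Z^n$ and $g\in\GL_n$ with eigenvalues $\alpha_1,\dots,\alpha_n$, put
\[\Delta_m(g)=\prod_{w\in S_n}\Big(\prod_i\alpha_{w(i)}^{m_i}-1\Big).\]
This is a polynomial over $\Z$ in the $c_j(g)$ and $\det(g)^{-1}$, and it is nonzero in every characteristic. Let $I_K^{(N)}$ be the subgroup of $I_K$ generated by the $N$-th powers.

\begin{lemma}\label{lem:special}
Let $\fp$ be a prime of $\T$ with $\rho_\fp(I_K)$ Zariski dense. There is a countable subset $Z\subset\T\smallsetminus\fp$ such that $\rho_\fq(I_K)$ is Zariski dense for every prime $\fq$ disjoint from $Z$.
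\end{lemma}

\begin{proof}
Each $\rho_\fp(I_K^{(N)})$ is Zariski dense. So for all $N$ and $m$ we can find $g,g_1,\dots,g_{n^2}\in I_K^{(N)}$ such that the elements $\Delta_m(g)$ and $\det(\tr(g_ig_j))$ of $\T$, computed by means of $D$, are not in $\fp$. Let $Z$ be the set of all these elements. Let $\fq$ be disjoint from $Z$, and $H$ the Zariski closure of $\rho_\fq(I_K)$. Taking $N=[H:H^\circ]$, we see that $H^\circ$ has rank $n$ and acts irreducibly. So it is $\GL_n$.
\end{proof}

\begin{theorem}\label{thm:global}
The group $\rho_\fp(I_K)$ is Zariski dense in $\GL_n$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\fp$ is an associated prime of $M/\varpi M$;
\item[(ii)] $\fp$ is a minimal prime of $\overline\T$;
\item[(iii)] $\fp$ is a minimal prime of $\T$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (i), Theorem \ref{thm:local} and Proposition \ref{prop:DPS} give the result for the semisimplification of $\rho_\fp|_{G_K}$. This is then irreducible, so it is equal to $\rho_\fp|_{G_K}$.

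Evaluation on a basis embeds $\overline\T$ in a finite direct sum of copies of $M/\varpi M$, so (ii) is a special case of (i). In the same way, a minimal prime of $\T$ kills a nonzero element of $M$, which we may take outside $\varpi M$. It is therefore contained in an associated prime of $M/\varpi M$, and (iii) follows from Lemma \ref{lem:special}.
\end{proof}

The locus where $\rho_\fp|_{I_K}$ is reducible is closed, being defined by the elements $\det(\tr(g_ig_j))$ with $g_i\in I_K$. The same holds for $\rho_\fp$ itself. The next result applies to both loci.

\begin{corollary}\label{cor:mu}
Let $J$ be an ideal of $\T$ such that $\rho_\fp(I_K)$ is Zariski dense for no prime $\fp\supset J$. Then $M/(\varpi,J)M$ is a torsion $\F[\![\cG]\!]$-module, and $\dim_\F S(\F)^{\cG^{p^m}}[J]=O(p^{m(d-1)})$.
\end{corollary}

\begin{proof}
The module $M/\varpi M$ has finitely many associated primes, by Step 1 of the proof of Proposition \ref{prop:points}. By Theorem \ref{thm:global}(i), none of them contains $J$. So some element of $J$ is injective on the finite free $\F[\![\cG]\!]$-module $M/\varpi M$, and its cokernel is torsion.

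Consequently the Hilbert--Samuel polynomial of $M/(\varpi,J)M$, for the maximal ideal of $\F[\![\cG]\!]$, has degree at most $d-1$. The dual of $S(\F)^{\cG^{p^m}}[J]$ is a quotient of this module, killed by the $dp^m$-th power of the maximal ideal. This gives the bound.
\end{proof}

\begin{corollary}\label{cor:curve}
Every maximal ideal $\fm$ of $\overline\T$ contains a prime $\fq$ with $\dim\overline\T/\fq=1$ such that $\rho_\fq(I_K)$ is Zariski dense. Thus there are a finite field $\F'$ and a continuous representation $G_F\to\GL_n(\F'[\![T]\!])$ with Zariski dense image, unramified at the good places of $\T$, whose reduction has semisimplification $\rho_\fm$.
\end{corollary}

\begin{proof}
Let $\fP\subset\fm$ be a minimal prime and $Z$ the set given by Lemma \ref{lem:special}. The domain $\overline\T/\fP$ is finite over a subring $\F[\![X_1,\dots,X_h]\!]$, with $h\geq1$ because $\rho_\fP$ has infinite image. Each element of $Z$ divides a nonzero element of this subring. Consider the compact space of substitutions $X_l\mapsto f_l(T)\in T\F[\![T]\!]$. A nonzero power series vanishes on a nowhere dense closed subset of it. By Baire's theorem, there is a substitution which kills neither $X_1$ nor any of these countably many elements. Take for $\fq$ a prime above its kernel. It has dimension one and is disjoint from $Z$.

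Finally, $\rho_\fq$ can be realized over a finite extension of the local field $k(\fq)$, and by compactness over its ring of integers.
\end{proof}

\end{document}
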